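# A proof of the Bonamy–Bousquet conjecture on colouring graph powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-th power of a graph of maximum degree $\Delta\ge3$ can be coloured greedily with $M$ colours, where $M$ is the Moore bound. Bonamy and Bousquet conjectured that, with finitely many exceptions, lists of size $M-k$ suffice. We prove this for every $k\ge3$, even for the Alon–Tarsi number. For large $\Delta$ we save $\Delta^{\varepsilon(k)}$ colours, with no exceptions. We also improve the Moore bound by a power of the degree for every diameter at least 3 and every odd girth at least 7.

## 1. Introduction

The power $G^k$ joins distinct vertices at distance at most $k$ in $G$. Throughout, $\Delta\ge3$ and
$$q=\Delta-1,\qquad M_j=1+\Delta(1+q+\dots+q^{j-1}),\qquad M=M_k .$$
If $G$ has maximum degree $\Delta$, then $G^k$ has maximum degree at most $M-1$.

**Conjecture** (Bonamy and Bousquet [3]). *For each $k\ge2$, the power $G^k$ is $(M-k)$-choosable for all but finitely many connected graphs $G$ of maximum degree at least 3.*

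Here $\Delta=\Delta(G)$ is not fixed: the set of exceptions must be finite over all degrees together.

### Previous results

The case $k=2$ follows from Cranston and Rabern [6], because there are only finitely many Moore graphs of diameter 2 [8]. For $k\ge3$, Bonamy and Bousquet [3] proved the bound $M-2$, also for online list colouring.

Pierron [10] studied ordinary colouring with $\Delta$ fixed. With finitely many exceptions for each $\Delta$, he saved $k-2$ colours, and $\Theta(q^{k/12})$ colours for large $k$. Cranston's survey [5, §5.5] quotes this fixed-degree result with a saving of $k$. It notes that list colouring is not covered, and it proposes the online version.

A graph of diameter $k$ has a complete $k$-th power. So the conjecture also requires an improvement of the Moore bound in the degree–diameter problem. That bound is asymptotically tight [4], and for decades it was improved only by small additive constants. Recently Garbe [7] improved it by $\Omega(\Delta^{1/2})$ for diameter 3 and by $\Omega(\Delta^{3/10})$ for diameter 5, answering a question of Bermond and Bollobás. He obtained similar results for girths 7 and 11. To my knowledge, no unbounded improvement was known for any other diameter or odd girth.

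### New results

The Alon–Tarsi number $\mathrm{AT}(H)$ is the least $t$ such that $\prod_{uv\in E(H)}(x_u-x_v)$ has a monomial, with nonzero coefficient, whose exponents are all less than $t$. It is monotone under taking subgraphs. It is an upper bound for the list chromatic number [1] and for the online list chromatic number [12].

**Theorem 1.** *For each $k\ge3$, all but finitely many connected graphs $G$ of maximum degree at least 3 satisfy $\mathrm{AT}(G^k)\le M-k$.*

This settles the conjecture and its online version. It follows from the next two theorems.

**Theorem 2.** *For each $k\ge3$ there are $\varepsilon>0$ and $\Delta_0$ such that, for $\Delta\ge\Delta_0$, every graph $G$ of maximum degree at most $\Delta$ satisfies $\mathrm{AT}(G^k)\le M-\Delta^\varepsilon$.*

Let $r=\lfloor (k-1)/2\rfloor$. Put $\tau=M_r$ if $k$ is odd, and $\tau=2(1+q+\dots+q^r)$ if $k$ is even.

**Theorem 3.** *Let $k\ge3$, and let $G$ be connected with maximum degree at most $\Delta$.*

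*(a) If $G$ is not $\Delta$-regular or has diameter greater than $2k$, then $\mathrm{AT}(G^k)\le M-\lfloor\tau/10\rfloor$.*

*(b) If $G$ is not $\Delta$-regular or has diameter at least $D_0$, then $\mathrm{AT}(G^k)\le M-k$. Here $D_0=2k$, except that for $(\Delta,k)\in\{(3,3),(4,3),(3,4)\}$ it is a larger absolute constant.*

Part (a) raises Pierron's exponent from $k/12$ to $\lfloor(k-1)/2\rfloor$.

To deduce Theorem 1, note that Theorem 2 leaves only finitely many degrees. For each of these, Theorem 3(b) bounds the diameter of an exception, and hence its order.

**Theorem 4.** *For each $k\ge3$ there is $\varepsilon>0$ such that the following hold for all large $\Delta$.*

*(a) Every graph of maximum degree at most $\Delta$ and diameter at most $k$ has at most $M-\Delta^\varepsilon$ vertices.*

*(b) Every graph of minimum degree at least $\Delta$ and girth at least $2k+1$ has at least $M+\Delta^\varepsilon$ vertices.*

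Theorem 4 is new for $k=4$ and all $k\ge6$. Our $\varepsilon$ is not explicit, so we do not improve Garbe's bounds for $k=3,5$.

### Method

We start from an idea of Huang, Santana and Yu [9] for strong edge-colouring. They save colours in one small region. They then repeatedly enlarge the region by an element that sees enough elements already in it, and they analyse the structure that arises if this fails to cover the graph.

We apply this growth rule to monomials of the graph polynomial (Section 2), and construct starting regions in Sections 3 and 4. If there is no starting region, then $G$ is close to a Moore graph. Section 5 excludes this for large $\Delta$ by an arithmetic argument.

## 2. The growth rule

Fix $k\ge3$. Following [10], we attach trees at vertices of degree less than $\Delta$. We use infinite trees, so that the result is $\Delta$-regular and has infinite diameter. Distances between the original vertices do not change. Thus in Sections 2–4, **$G$ is connected, $\Delta$-regular and possibly infinite.**

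Two distinct vertices *see* each other if their distance is at most $k$. Otherwise they are *far*. Let $B(v)$ be the ball of radius $k$ about $v$, and put $\operatorname{def}(v)=M-|B(v)|$. For a finite set $W$, let $f_W$ be the graph polynomial of $G^k[W]$, defined up to sign.

Fix an integer $s\ge1$. Call $G$ *$s$-good* if $\mathrm{AT}(G^k[W])\le M-s$ for every finite $W$. Call a finite set $W$ *light* if $f_W$ has a monomial in which each $x_v$ has exponent at least $s-\operatorname{def}(v)$.

**(L1)** *If $W$ is light, then $\mathrm{AT}(G^k[W])\le M-s$.*

Indeed, let $d_v\le M-1-\operatorname{def}(v)$ be the degree of $v$ in $G^k[W]$. We have $f_W(1/x)\prod x_v^{d_v}=\pm f_W(x)$. So a monomial with exponents $m_v\ge s-\operatorname{def}(v)$ gives one with exponents $d_v-m_v\le M-s-1$.

**(L2)** *If $W$ is light and $v\notin W$ sees $p\ge s-\operatorname{def}(v)$ vertices of $W$, then $W\cup\{v\}$ is light.*

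Indeed, the coefficient of $x_v^p$ in $f_{W\cup\{v\}}$ is $\pm f_W$.

Regard edges as segments of length 1. A *centre* is a vertex if $k$ is odd, and the midpoint of an edge if $k$ is even. The *cell* $C(c)$ is the set of vertices within distance $(k-1)/2$ of the centre $c$. A cell has diameter at most $k-1$, and the neighbourhood of any vertex lies in a cell. In the $\Delta$-regular tree, a cell has $\tau\ge\Delta+1$ vertices.

The universal covering map sends a tree ball with $M$ vertices onto $B(v)$. It therefore reduces the size of any subset of that ball by at most $\operatorname{def}(v)$. Hence
$$\operatorname{dist}(v,c)\le\tfrac{k+1}2\quad\Longrightarrow\quad C(c)\subseteq B(v)\ \text{ and }\ |C(c)|\ge\tau-\operatorname{def}(v).\tag{1}$$

**(L3)** *Let $o$ be a vertex or an edge midpoint, and let $v$ be a vertex with $\operatorname{dist}(v,o)\ge(k+1)/2$. Then $v$ sees all of some cell that has at least $\tau-\operatorname{def}(v)$ vertices, each closer to $o$ than $v$ is.*

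To see this, apply (1) to the point at distance $(k+1)/2$ from $v$ on a shortest path to $o$.

**Lemma 5.** *Let $s\le\tau$. Then $G$ is $s$-good in each of the following cases.*

1. *Some light set contains $s$ vertices of one cell.*
2. *Some cell contains $s$ vertices with $\operatorname{def}\ge s$.*
3. *Some cell has at most $\tau-s$ vertices.*

*Proof.* Any finite set of vertices with $\operatorname{def}\ge s$ is light. So case 2 reduces to case 1, and in case 3 the cell is light by (1). In case 1, we add the rest of the cell using (L2).

In every case, some light set now contains a whole cell $C(c)$. Add the other vertices in order of distance from $c$, using (L3) and (L2). Every finite set is eventually contained in a light set, and (L1) applies. ∎

## 3. Far pairs

The next lemma is an algebraic form of the classical device of giving nonadjacent vertices the same colour.

**Lemma 6.** *Let $s\le\tau$, and let $\{a_i,b_i\}$, $1\le i\le s$, be disjoint far pairs. If some cell contains $5s$ vertices that see every $a_i$ and every $b_i$, then $G$ is $s$-good.*

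*Proof.* Let $K$ consist of those $5s$ vertices, and let $W$ be $K$ together with the pairs. We use vertex names as variables. Let $V$ be the Vandermonde determinant in these $7s$ variables, and put $f^*=V/\prod_i(a_i-b_i)$.

Give the variables of $K$ the exponents $s,\dots,6s-1$. The coefficient of this monomial in $V$ is, up to sign, the determinant in the remaining variables with exponents
$$\{0,\dots,s-1\}\cup\{6s,\dots,7s-1\}.$$
Take the part of this determinant that has total degree $6s+2i-2$ in $a_i,b_i$ for each $i$. Each pair must receive one low and one high exponent. By induction on $i$, these are $i-1$ and $6s+i-1$. The corresponding part of $f^*$ is therefore
$$\pm\prod_{i=1}^s(a_ib_i)^{i-1}\,\frac{a_i^{6s}-b_i^{6s}}{a_i-b_i}.$$
So $f^*$ has a monomial with exponents at least $s$ on $K$ and at least $3s-1$ elsewhere.

Now $f^*=f_Wg$, where $g$ involves only the $a_i$ and $b_i$ and has degree at most $2s-2$ in each of them. Hence $f_W$ has a monomial with all exponents at least $s$. Apply Lemma 5. ∎

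**Lemma 7.** *Suppose $s\le\tau/10$ and $G$ is not $s$-good. For any two cells $C,D$ there is a set $Z$ of at most $2s$ vertices such that $(C\cup D)\setminus Z$ contains no far pair. Moreover, $G$ has diameter at most $2k$.*

*Proof.* By Lemma 5, every cell has more than $9s$ vertices. The first assertion is trivial for $D=C$. By connectivity, it suffices to pass from $D$, with its set $Z$, to a cell $D'$ whose centre is at distance 1 from that of $D$.

Each of the more than $7s$ vertices of $D\setminus Z$ is within distance $k$ of all of $(C\setminus Z)\cup D'$. By Lemma 6, the latter set does not contain $s$ disjoint far pairs. So the graph of far pairs on $C\cup D'$ has matching number $\nu<3s$.

This graph is bipartite, with all edges between $C\setminus D'$ and $D'\setminus C$. By König's theorem it has a vertex cover $Z'$ consisting of exactly one end of each edge of a maximum matching.

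Suppose $\nu>2s$. Then $s$ matching edges have their $Z'$-end in the same cell $E\in\{C,D'\}$. Each of the more than $6s$ vertices of $E\setminus Z'$ sees these ends, since they lie in $E$. It also sees the other ends, since $Z'$ is a cover. This contradicts Lemma 6. Hence $|Z'|\le2s$, as required.

Finally, each vertex is within distance $k/2$ of all of some cell. Any two cells contain vertices at distance at most $k$ from each other. So the diameter is at most $2k$. ∎

This proves Theorem 3(a). (If $\tau<10$, that statement is just the greedy bound.)

## 4. Saving $k$ colours along a shortest path

In this section $s=k$. Put $h=k+1$ and $N=\binom h2$. Take variables $z_i$ indexed modulo $h$, with Vandermonde determinant $V(z)$ and elementary symmetric polynomials $e_j(z)$. Define
$$\int g=\text{the coefficient of }(z_0\cdots z_k)^k\text{ in }V(z)\,g(z).$$
For $j\ge1$, the polynomial $Ve_j$ is alternating of degree greater than $N$. Each of its monomials has distinct exponents, and so has an exponent greater than $k$. In particular, $\int$ vanishes on multiples of $e_j(z)$.

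This is the standard top-degree functional on the coinvariant algebra. For an earlier use of graph polynomials on powers of cycles, see [11].

**Lemma 8.** *Let $P=(v_i)$ be a shortest path with at least $h$ vertices, indexed by consecutive integers. Let $u_1,\dots,u_m$ be distinct vertices off $P$, and put $I_j=\{i:u_j\text{ sees }v_i\}$. Suppose that each $j$ satisfies one of the following.*

*(A) $I_j$ contains $h$ consecutive integers.*

*(B) $u_j$ sees at least $k-\operatorname{def}(u_j)$ of $u_1,\dots,u_{j-1}$.*

*Suppose also that the polynomial*
$$Q(y_1,\dots,y_m)=\int\prod_{j=1}^m\prod_{i\in I_j}(y_j-z_i)$$
*is nonzero. Then $G$ is $k$-good.*

*Proof.* We may assume $P=v_0\dots v_L$. Let $x_i$ be the variable of $v_i$ and $y_j$ that of $u_j$. Put $U=\{u_1,\dots,u_m\}$.

The polynomial $f_P=\prod_{0<j-i\le k}(x_j-x_i)$ is divisible by the Vandermonde determinant of any $h$ consecutive variables. So $f_P\cdot(x_i+\dots+x_{i+k})$ lies in the ideal $(x_0^h,\dots,x_L^h)$. By subtraction, so does $f_P\cdot(x_i-x_{i+h})$.

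When computing the coefficient of $\prod x_i^k$ in a product $f_Pg$, we may therefore reduce all indices in $g$ modulo $h$. Extracting $x_L^k,x_{L-1}^k,\dots,x_h^k$ in turn shows that this coefficient is $\pm\int g(z_0,\dots,z_L)$. Hence the coefficient of $\prod x_i^k$ in $f_{P\cup U}$ is $\pm Qf_U$.

Take the leading monomial of $Qf_U$ in the lexicographic order with $y_m>\dots>y_1$. It is the product of the leading monomials of $Q$ and $f_U$.

- In case (A), $y_j^h$ divides $Q$, because $\prod_{i=0}^k(y_j-z_i)$ equals $y_j^h$ modulo $e_1,\dots,e_h$.
- In case (B), $y_j$ has exponent at least $k-\operatorname{def}(u_j)$ in the leading monomial of $f_U$.

Thus $P\cup U$ is light. Any $k$ consecutive vertices of $P$ lie in a cell, and $k\le\tau$, so Lemma 5 applies. ∎

### Proof of Theorem 3(b) when $\tau\ge2k$

For $k=3,4,5$ we have $\tau=\Delta+1,\ 2\Delta,\ \Delta^2+1$ respectively. Also, $\tau$ increases by at least 2 when $k$ increases by 1. So $\tau\ge2k$ except for the three pairs listed in the theorem.

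Take a shortest path $v_0\dots v_{2k}$. Let $P=v_0\dots v_k$, with midpoint $o$. Let $u_1,\dots,u_m$ be the vertices off $P$ within distance $3k/2$ of $o$, in order of distance from $o$.

Those within distance $k/2$ of $o$ satisfy (A). The others satisfy (B) by (L3), since a cell contains at most $k$ vertices of $P$ and $\tau-k\ge k$.

For $1\le i\le k$, the vertex $v_{k+i}$ is one of the $u_j$, and its index set is $\{i,\dots,k\}$. In $Q$, take exponent 0 for these $k$ variables and exponent $|I_j|$ for every other $y_j$. The coefficient is $\pm\int z_1z_2^2\cdots z_k^k=\pm1$. So Lemma 8 applies. ∎

### Proof of Theorem 3(b) in the remaining cases

Now $k\in\{3,4\}$. Take a sufficiently long shortest path $(v_i)$. For each index $p$ at least $h$ from its ends, choose a neighbour $u(p)$ of $v_p$ off the path. Put $I(p)=\{i:u(p)\text{ sees }v_i\}$. Then
$$[p-k+1,\,p+k-1]\subseteq I(p)\subseteq[p-h,\,p+h],\qquad \max I(p)-\min I(p)\le2k.$$
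So every residue modulo $h$ occurs once or twice in $I(p)$. The set $J(p)$ of residues occurring once is contained in $\{p-1,p,p+1\}$. It is nonempty because $|I(p)|<2h$.

Divide the indices into periods of length $h$. By the pigeonhole principle, there are sets $J_a$ ($a\in\mathbb Z/h$) and $N+2$ periods, pairwise at least $10h$ apart, throughout which $J(p)=J_{p\bmod h}$. We will use at most one vertex $u(p)$ from each of these periods.

**Blocks.** Say that two residues are in the same *block* if they belong to exactly the same sets $J_a$. Any three consecutive residues contain some $J_a$, and hence contain a block. As $h\le5$, this excludes blocks of size at least 4. It also excludes a pair together with a triple, since only three of the five consecutive triples could then contain a block. So apart from singletons, there are at most two pairs or there is one triple.

Let $V_*$ be the product of the Vandermonde determinants of the blocks, and let $d\le3$ be its degree. For a form $g$ of degree $d$, let $\langle g\rangle$ be the number $g(\partial)V_*$.

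Write $\equiv$ for congruence modulo the elementary symmetric polynomials of the individual blocks. As differential operators these annihilate $V_*$, since the result would be alternating of too small a degree. So $\langle g\rangle$ depends only on the class of $g$. If $a$ lies in a block of size $b$, then $z_a^b\equiv0$.

Put $\ell_a=\sum_{i\in J_a}z_i$. Choose a generic linear combination $\ell=\sum\lambda_iz_i$ of the $\ell_a$, so that $\lambda_i=\lambda_j$ exactly when $i$ and $j$ share a block. We claim that
$$\langle g\rangle\ne0\quad\Longrightarrow\quad\int g\,\ell^{N-d}\ne0.\tag{2}$$
The polynomial $\int(\sum t_iz_i)^N$ is nonzero, alternating in $t$, and of degree $N$. So it is a nonzero multiple of $V(t)$. Apply $g(\partial_t)$ and evaluate at $t=\lambda$. The lowest-degree part of $V(\lambda+t)$ is a nonzero multiple of $V_*(t)$, and (2) follows.

**Choosing the ends of $P$.** Let $X$ be a nonempty set of residues. In the last selected period, choose $p$ such that the residue of $p+k-1$ lies in $X$. End $P$ just before the largest element of $I(p)$ whose residue lies in $X$.

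This removes from $I(p)$ a set $R\subseteq\{p+k-1,p+k,p+k+1\}$, exactly one element of which has its residue in $X$. At least $2k-2\ge h$ consecutive indices remain, so $u(p)$ satisfies (A). The multiplicities of residues in $I(p)$ are constant on blocks, so
$$\Gamma:=\prod_{i\in I(p)\setminus R}(1+z_i)\equiv\prod_{i\in R}(1+z_i)^{-1}.$$
Choose the start of $P$ symmetrically in the first selected period, using a set $X'$. This gives $R'$ and $\Gamma'$.

Let $\Gamma_i$ and $\Gamma'_j$ denote homogeneous parts. We now find $g=\Gamma_i\Gamma'_j$ of degree $d$ with $\langle g\rangle\neq0$. Where $X$ or $X'$ is not specified, it is arbitrary.

- *Only singletons.* Take $g=1$.
- *One pair $\{a,a'\}$.* Take $X=\{a,a'\}$ and $g=\Gamma_1\equiv\pm z_a$.
- *Two pairs $\{a,a'\}$ and $\{b,b'\}$.* Take these as $X$ and $X'$. If $\Gamma$ or $\Gamma'$ is congruent to $(1\pm z_a)(1\pm z_b)$, take its quadratic part. Otherwise $\Gamma\equiv1\pm z_a$ and $\Gamma'\equiv1\pm z_b$, and we take $\Gamma_1\Gamma'_1$. Either way $g\equiv\pm z_az_b$.
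- *One triple $\{a,b,c\}$.* Take it as $X$, and say $R$ contains the residue $a$. Take $X'=\{b,c\}$, and say $R'$ contains $b$. Then $\Gamma_2\equiv z_a^2$, and $\Gamma'_1$ is congruent to $-z_b$ or $-z_a-z_b$. So $g=\Gamma_2\Gamma_1'\equiv-z_a^2z_b$.

In each case $\langle g\rangle\ne0$. Expanding $\ell^{N-d}$ in (2), we obtain residues $a_1,\dots,a_{N-d}$ with
$$\int g\prod_j\ell_{a_j}\ne0.$$
Choose indices $p_j$ with residues $a_j$ in distinct intermediate periods. Apply Lemma 8 to the vertices $u(p_j)$ and the two vertices chosen at the ends. All of them satisfy (A). Since $\sum_{i\in I(p_j)}z_i=2e_1(z)-\ell_{a_j}$, the last integral is, up to sign, a coefficient of $Q$. Hence $Q\ne0$. ∎

## 5. No graph of large degree is close to a Moore graph

Define $F_0=1$, $F_1=x+1$ and $F_{j+1}=xF_j-qF_{j-1}$, and put $F=F_k$. Let $A$ be the adjacency matrix of a $\Delta$-regular graph. It is standard that $F(A)_{uv}$ counts the non-backtracking walks of length at most $k$ from $u$ to $v$ (see [7, §2]).

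**Proposition 9.** *Fix $k\ge3$. There is no sequence of finite $\Delta$-regular graphs with $\Delta\to\infty$, together with numbers $1\le\delta=\Delta^{o(1)}$, such that:*

*(i) all but $o(n)$ of the $n$ adjacency eigenvalues $\theta$ satisfy $|F(\theta)|\le\delta$;*

*(ii) every ball of radius $k-1$ has at least $M_{k-1}-\delta$ vertices.*

Step 3 below is Garbe's determinant argument [7]. The use of discriminants in Step 4 goes back to Schur and Fekete. The pairing of nearly opposite roots in Step 5 comes from the proof that Moore graphs do not exist [2].

*Proof.* Suppose there is such a sequence. Put $h=k+1$, $t=q^{-1/2}$ and $\varphi_i=i\pi/h$ for $1\le i\le k$.

**Step 1: the roots of $F$.** The recurrence gives
$$F(2\sqrt q\cos\psi)=q^{k/2}\,\frac{\sin h\psi+t\sin k\psi}{\sin\psi}.$$
So the roots are $\rho_i=2\sqrt q\cos\psi_i$, where $\psi_i=\varphi_i+g(\psi_i)$ and
$$g(\psi)=\frac1h\arg\bigl(1+te^{\sqrt{-1}\,\psi}\bigr)=\frac1h\Bigl(t\sin\psi-\frac{t^2}2\sin2\psi+\frac{t^3}3\sin3\psi-\cdots\Bigr).$$
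By Lagrange inversion,
$$2\cos\psi_i=2\cos\varphi_i+\sum_{m\ge1}\frac1{m!}\,\frac{d^{m-1}}{d\varphi^{m-1}}\bigl[-2\sin\varphi\; g(\varphi)^m\bigr]_{\varphi=\varphi_i}.$$
The terms $m=1,2,3$ contribute to the coefficient of $t^3$ the multiples $-\frac2{3h}$, $\frac2{h^2}$ and $-\frac4{3h^3}$ of $\sin\varphi_i\sin3\varphi_i$. Collecting terms gives
$$\rho_i=\alpha_i\sqrt q-w_i+\beta_iq^{-1/2}+\gamma_iq^{-1}+O(q^{-3/2}),\tag{3}$$
where
$$\alpha_i=2\cos\varphi_i,\qquad w_i=\frac2h\sin^2\varphi_i,\qquad\beta_i=\frac{2h-3}{h^2}\sin^2\varphi_i\cos\varphi_i,$$
$$\gamma_i=-\kappa\sin\varphi_i\sin3\varphi_i,\qquad\kappa=\frac{2k(k-1)}{3h^3}.$$
Since $h\ge4$, orthogonality of the cosines gives
$$w\cdot\gamma=-\frac{\kappa}{2h}\sum_{i=1}^{k}(1-\cos2\varphi_i)(\cos2\varphi_i-\cos4\varphi_i)=\frac\kappa4\ne0.\tag{4}$$

Call an eigenvalue $\theta$ *stray* if $|F(\theta)|>\delta$. The polynomial $F$ is monic, and its roots are $\Omega(\sqrt q)$ apart. So every other eigenvalue satisfies
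$$|\theta-\rho_i|\le q^{-(k-1)/2+o(1)}\tag{5}$$
for exactly one $i$. We then say that $\theta$ lies in *cluster $i$*.

**Step 2: cluster $i$ contains $(w_i+o(1))n$ eigenvalues.** Let $m_j$ count the closed walks of length $j$ from the end of a one-way infinite path. We claim that for every vertex $v$,
$$(A^j)_{vv}=(m_j+o(1))\,q^{j/2}\qquad(0\le j\le2k-2).$$

Split a closed walk into two walks from $v$, of fixed lengths at most $k-1$, and lift both to the covering tree. Pairs of lifts with equal endpoints are closed walks in the tree. They contribute $(m_j+o(1))q^{j/2}$.

By (ii), at most $4\delta^2$ pairs of distinct endpoints have the same image. The tree has $O(q^{(a-b)/2})$ walks of length $a$ from the root to a given vertex at depth $b$. So each such pair contributes $O(q^{(j-1)/2})$, and the claim follows.

Thus the $j$-th moment of the numbers $\theta/\sqrt q$ tends to $m_j$ for $j\le2k-2$. By Cauchy–Schwarz and (i), stray eigenvalues contribute $o(1)$ to the moments of order at most $k-1$. Hence the proportions $\mu_i$ of eigenvalues in the clusters satisfy $\sum_i\mu_i\alpha_i^j\to m_j$ for $0\le j\le k-1$.

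The $\alpha_i$ are the eigenvalues of the path on $k$ vertices, and the $w_i$ are the squared first entries of its unit eigenvectors. So $\sum_iw_i\alpha_i^j=m_j$ for these $j$. Since the $\alpha_i$ are distinct, $\mu_i\to w_i$.

**Step 3: the case $k=3$.** Here $w_2=1/2$ and $\rho_2=-1/2+O(1/q)$. So $|2\theta+1|\le q^{-1+o(1)}$ for $(1/2+o(1))n$ eigenvalues. In the other two clusters $|2\theta+1|=O(\sqrt q)$, and stray eigenvalues satisfy $|2\theta+1|\le2\Delta+1$. Therefore
$$|\det(2A+I)|\le q^{(-1/4+o(1))n}<1.$$
This is impossible, because the determinant is an odd integer. From now on, $k\ge4$.

**Step 4: factors of the characteristic polynomial.** Factor the characteristic polynomial into monic irreducible integer polynomials. The *type* of a factor is the vector in $\mathbb Z^k$ that counts its roots in each cluster. Say that a vector *occurs* in a graph if it is the type of a factor with no stray root.

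By a diagonal argument, pass to a subsequence in which each vector of $\mathbb Z^k$ occurs either in only finitely many graphs or in all but finitely many. Call vectors of the second kind *persistent*. Let $\Lambda\subseteq\mathbb R^k$ be spanned by the persistent vectors and $\mathbf 1=(1,\dots,1)$.

We claim that $w\in\Lambda$. Otherwise, choose a linear functional $\lambda$ that vanishes on $\Lambda$ and has $\lambda(w)=1$.

Let $\eta\to0$ be the proportion of stray eigenvalues. The factors whose proportion of stray roots exceeds $\sqrt\eta$ account for at most $\sqrt\eta\,n$ eigenvalues. Average over the other factors, weighted by degree and multiplicity. By Step 2, each sufficiently late graph has a factor, of degree $D$ and type $v$ say, with at most $\sqrt\eta D$ stray roots and
$$\lambda(v)\ge D/2.\tag{6}$$

Suppose $D$ is bounded along a subsequence. These factors then eventually have no stray root, and some type repeats infinitely often. That type is persistent, which contradicts (6).

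So $D\to\infty$. Along a subsequence, $v/D$ tends to a probability vector $p$. The discriminant of the factor is a nonzero integer, so
$$\prod_{\theta\ne\theta'}|\theta-\theta'|\ge1,$$
where the product is over ordered pairs of its roots. Roots in the same cluster differ by at most $q^{-(k-1)/2+o(1)}$. Roots in different clusters differ by $O(\sqrt q)$. The $o(D^2)$ pairs involving a stray root differ by at most $2\Delta$. Taking logarithms and dividing by $D^2\log q$, we get in the limit
$$0\le-\frac{k-1}2\sum p_i^2+\frac12\Bigl(1-\sum p_i^2\Bigr)=\frac12\Bigl(1-k\sum p_i^2\Bigr).$$
By Cauchy–Schwarz, $p=\mathbf 1/k$. Then $\lambda(p)=0$, which again contradicts (6). This proves that $w\in\Lambda$.

**Step 5: traces.** The sum of the roots of a monic integer polynomial is an integer. So $\sum\rho_i$ is an integer. As $k\ge4$, (5) also shows that $\sum v_i\rho_i$ is within $o(1/q)$ of an integer for each persistent $v$.

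Any rational $v\in\Lambda$ is a rational combination of $\mathbf 1$ and finitely many persistent vectors. Hence there is a fixed integer $L\ge1$ such that $L\sum v_i\rho_i$ is within $o(1/q)$ of an integer.

Suppose further that $v$ is *symmetric*, meaning that $v_i=v_{h-i}$ for all $i$. Then $v\cdot\alpha=v\cdot\beta=0$. By (3), there is a sequence of integers of the form
$$-L\,(v\cdot w)+L\,(v\cdot\gamma)/q+o(1/q).$$
A convergent sequence of integers is eventually constant, so $v\cdot\gamma=0$.

The symmetric vectors of $\Lambda$ form a subspace defined over $\mathbb Q$, so this subspace is spanned by rational vectors. It contains $w$. Hence $w\cdot\gamma=0$, contradicting (4). ∎

## 6. Proofs of Theorems 2 and 4

*Proof of Theorem 2.* Suppose the theorem fails for some $k$. After taking components and attaching trees, we obtain connected $\Delta$-regular graphs $G$ that are not $s$-good, where $\Delta\to\infty$ and $1\le s=\Delta^{o(1)}$. Eventually $10s\le\tau$, so $G$ is finite by Lemma 7. Let $n$ be its order. We verify the hypotheses of Proposition 9 with $\delta=s$.

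By Lemma 5, each cell has fewer than $s$ vertices with $\operatorname{def}\ge s$. So each vertex $v$ has a neighbour $u$ with $\operatorname{def}(u)<s$. In the covering tree, the ball of radius $k-1$ about a lift of $v$ lies in the ball of radius $k$ about a lift of $u$. This gives (ii).

Fix a cell $C$. Call $v$ *bad* if $\operatorname{def}(v)\ge s$ or $v$ is far from more than $2s$ vertices of $C$. By Lemmas 5 and 7, every cell contains at most $3s$ bad vertices. The same is then true of every neighbourhood. By regularity, there are at most $3sn/\Delta=o(n)$ bad vertices.

The other vertices do not contain $s$ disjoint far pairs. Otherwise, at least $\Delta-4s^2-2s\ge5s$ vertices of $C$ would see all their ends, contrary to Lemma 6. Delete the bad vertices and a maximal family of disjoint far pairs among the rest. This leaves a set $X$ of $n-o(n)$ vertices that has no far pair and on which $\operatorname{def}<s$.

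The principal submatrix of $F(A)$ on $X$ is the all-ones matrix plus a symmetric nonnegative matrix. The row sum of the latter at $v$ is at most $\operatorname{def}(v)<s$. So all but at most one of the eigenvalues of this submatrix lie in $[-s,s]$. By Cauchy interlacing, all but $o(n)$ eigenvalues of $F(A)$ lie in $[-s,s]$. This is (i), and Proposition 9 gives a contradiction. ∎

*Proof of Theorem 4.* In (a), $G^k$ is complete, so $|V(G)|\le\mathrm{AT}(G^k)$ and Theorem 2 applies.

If (b) fails, there are graphs of minimum degree at least $\Delta\to\infty$, girth at least $2k+1$ and order $M+e$, where $0\le e\le\Delta^{o(1)}$. A vertex of degree greater than $\Delta$ would force $e\ge q^{k-1}$, so these graphs are eventually $\Delta$-regular.

Then $F(A)$ is the all-ones matrix minus the adjacency matrix of the $e$-regular graph of far pairs. So (i) holds with $\delta=e+1$, and (ii) holds because of the girth. This contradicts Proposition 9. ∎
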